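\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Contact homology detects universal tightness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed contact $3$-manifold with vanishing contact homology has an overtwisted finite cover. More precisely, the contact homology generated by contractible Reeb orbits is non-zero if and only if the manifold is universally tight. The proof lifts the contact homology algebra to the universal cover. There a holomorphic curve of bounded energy can only travel a bounded distance, so each cycle can be examined inside a large Darboux ball. In the aspherical case the lifted algebra therefore has homology $\Q$, and an equivariant homotopy brings this back to the closed manifold. As an application, there is no Liouville cobordism from a universally tight $3$-manifold to an overtwisted one.
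\end{abstract}

\maketitle

\section{Introduction}
Overtwisted contact $3$-manifolds have vanishing contact homology, by a theorem of Eliashberg and Yau \cite{Yau}. Bourgeois and van Koert \cite{BvK} found the same phenomenon in every dimension: a left-handed stabilization creates a Reeb orbit that bounds exactly one holomorphic plane. Casals, Murphy and Presas \cite{CMP} later identified left-handed stabilizations with the overtwisted manifolds of \cite{BEM}.

Bourgeois and van Koert called a contact manifold \emph{algebraically overtwisted} if its contact homology vanishes. In dimension $3$ they knew no examples besides the overtwisted ones. This raised the question whether the algebraic condition implies the geometric one.

Taken literally, it does not. Avdek \cite{Avdek} found a tight contact $3$-manifold with vanishing contact homology, and many more are now known, see \cite{ALZ}. Zhou \cite{Zhou} proved vanishing for a large class of contact $(+1)$-surgeries without deciding whether they are overtwisted. In the other direction, proofs of non-vanishing have started from extra structure, such as a symplectic filling or a Reeb flow whose orbits can be controlled.

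We shall show that in dimension $3$ the implication becomes true after passing to a finite cover. Recall that a contact manifold is {\bf universally tight} if its universal cover is tight, and {\bf virtually overtwisted} if some finite cover is overtwisted. The fundamental group of a closed $3$-manifold is residually finite \cite{AFW}, so in dimension $3$ exactly one of the two holds. Our task is thus to prove that universally tight $3$-manifolds have non-zero contact homology.

Such manifolds need not be strongly fillable \cite{El96}, and their Ozsv\'ath--Szab\'o invariant can vanish \cite{Ghiggini}. The closest earlier results concern {\bf hypertight} manifolds, that is, those with a Reeb flow without contractible closed orbits. These have non-zero contact homology, since there are no holomorphic planes, and they are universally tight by Hofer's theorem \cite{Hofer}. Colin and Honda \cite{CH05} and Zung \cite{Zung} proved that large classes of universally tight manifolds are hypertight. To our knowledge it is open whether all aspherical ones are. We do not construct any Reeb flow. Instead we show that in the aspherical case the contractible orbits of an arbitrary non-degenerate Reeb flow cancel algebraically.

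\subsection{Remarks and summary of results}
We use the contact homology algebra of \cite{EGH}, with rational coefficients, as constructed by Pardon \cite{Pardon}. We write $A(Y)$ for the differential graded algebra and $HC_*(Y,\xi)$ for its homology. The non-contractible orbits generate a differential ideal. The quotient $A^c(Y)$ is generated by the contractible orbits, and its homology $HC^c_*(Y,\xi)$ is the {\bf contractible contact homology}. Our main result is the following.

\begin{theorem}\label{thm:main}
For a closed connected cooriented contact $3$-manifold $(Y,\xi)$ the following are equivalent.
\begin{enumerate}
\item $(Y,\xi)$ is universally tight.
\item $HC^c_*(Y,\xi)\neq 0$.
\item No finite cover of $(Y,\xi)$ is algebraically overtwisted.
\end{enumerate}
In particular, an algebraically overtwisted contact $3$-manifold has an overtwisted finite cover.
\end{theorem}

By Avdek's example the cover cannot be omitted. Vanishing over the group ring $\Q[H_2(Y)]$, which is the convention of \cite{BvK}, implies vanishing over $\Q$. So the last statement holds for that convention too. The theorem shows for instance that the algebraically overtwisted $3$-manifolds in \cite{Avdek,ALZ,Zhou} are all virtually overtwisted.

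The main step is a computation that is valid in any dimension.

\begin{theorem}\label{thm:cover}
Let $(Y,\xi)$ be a closed connected cooriented contact manifold of dimension $2n-1\geq 3$ with residually finite fundamental group. Suppose that its universal cover is contactomorphic to the standard $\R^{2n-1}$, or more generally to the universal cover of some closed hypertight contact manifold. Then $HC^c_*(Y,\xi)=\Q$.
\end{theorem}

Hence for an aspherical contact $3$-manifold, $HC^c_*$ equals $\Q$ in the universally tight case and $0$ otherwise. We shall also see that Theorem~\ref{thm:cover} provides a cylindrical contact homology for every universally tight aspherical $3$-manifold.

Since contact homology is functorial, we obtain statements in which it does not appear. A cobordism from $Y_-$ to $Y_+$ has concave boundary $Y_-$ and convex boundary $Y_+$.

\begin{corollary}\label{cor:cob}
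Let $X$ be a connected Liouville cobordism from $Y_-$ to $Y_+$, where $Y_\pm$ are closed connected contact $3$-manifolds and $Y_-$ is universally tight.
\begin{enumerate}
\item $Y_+$ is tight.
\item If $\pi_1(Y_+)\to\pi_1(X)$ is injective, then $Y_+$ is universally tight.
\item If $Y_-$ is aspherical, then $Y_+$ is not the standard $S^3$.
\end{enumerate}
\end{corollary}

By (3), an aspherical manifold obtained by contact $(+1)$-surgery on a Legendrian link in the standard $S^3$ is virtually overtwisted. So is every aspherical hypersurface of restricted contact type in $\R^4$.

The characterization in Theorem~\ref{thm:main} relies on Eliashberg's uniqueness theorems for tight contact structures, and we make no such claim in higher dimensions.

\subsection{Plan of the paper}
Section~\ref{sec:prelims} collects the properties of contact homology that we need. In Section~\ref{sec:complex} we lift the chain complex to the universal cover and explain how to descend from there. Section~\ref{sec:curves} contains the analytic part, a bound on the distance that a holomorphic curve can travel. We use it in Section~\ref{sec:computation} to prove Theorem~\ref{thm:cover}. Section~\ref{sec:sums} treats connected sums and cobordisms, and completes the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:cob}.

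\section{Preliminaries and setup}\label{sec:prelims}

\subsection{Almost complex structures}
We view the symplectization $SY$ as the set of positive multiples of a contact form in $T^*Y$. A contact form $\lambda$ identifies it with $\R\times Y$ with Liouville form $e^a\lambda$. An almost complex structure $J$ is {\bf cylindrical} for $\lambda$ if it is $\R$-invariant, sends $\partial_a$ to the Reeb field and restricts to a $d\lambda$-compatible complex structure on $\xi$.

\begin{definition}
Let $\lambda^\pm$ be contact forms for $\xi$ with $2\lambda^+>\lambda^-$, and let $J^\pm$ be cylindrical for $\lambda^\pm$. An {\bf interpolation} from $(\lambda^+,J^+)$ to $(\lambda^-,J^-)$ is a tame almost complex structure $\hat J$ on $SY$ that equals $J^+$ above the graph of $e\lambda^+$ and $J^-$ below the graph of $e^{-1}\lambda^-$. It {\bf equals $(\lambda,J)$ over} a set $W\subset Y$ if $\lambda^\pm=\lambda$ on $W$ and $\hat J=J^\pm=J$ over $W$.
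\end{definition}

Tame complex structures form a contractible space. Hence interpolations exist, and they can be chosen equal to $(\lambda,J)$ over a compact domain over which both given pairs equal $(\lambda,J)$. A cylindrical structure is an interpolation from a pair to itself.

By a {\bf curve} we shall mean a punctured holomorphic sphere with exactly one positive puncture, which is asymptotic to closed Reeb orbits at all punctures. The buildings that occur in contact homology are trees of such curves \cite{BEHWZ}.

\subsection{Virtual counts}\label{sec:counts}
Let $Y$ be closed and $\lambda$ non-degenerate. A {\bf type} $T$ consists of a parametrized closed Reeb orbit $\gamma$, parametrized closed orbits $\gamma_1,\dots,\gamma_k$ with $k\geq0$, and a homotopy class of maps of a genus $0$ surface with positive boundary $\gamma$ and negative boundary $\gamma_1,\dots,\gamma_k$. Let $\Mbar(T)$ be the compactified moduli space of curves of type $T$ with asymptotic markers. Its strata are indexed by the trees of types that glue to $T$. We recall the following from \cite[Theorem~1.1 and Section~4]{Pardon}.

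\begin{itemize}
\item[(V1)] An auxiliary choice $\theta$ assigns a rational count $n(T)$ to each type of virtual dimension $0$. The counts are invariant under isomorphisms of types, with signs governed by the orientation lines of the orbits. There are such counts for a completed Liouville cobordism, for any given choices at its two ends. The same holds for one-parameter families of cobordisms, including those that stretch a neck. For families, types may be disconnected.
\item[(V2)] If $\Mbar(T)$ is regular, then $n(T)$ is its signed count. In particular $n(T)=0$ if $\Mbar(T)$ is empty.
\item[(V3)] For each single type $T$ of virtual dimension $1$, the weighted sum of the counts of the codimension $1$ strata of $\Mbar(T)$ is zero.
\end{itemize}

Let $V$ be the sum of the rational orientation lines of all parametrized closed orbits, modulo the identifications given by rotating the parameter. It has one generator $q_\gamma$ for each good orbit, while $q_\gamma=0$ for a bad orbit. Then $A(Y)$ is the free graded commutative algebra on $V$, and
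\begin{equation}\label{eq:diff}
\partial q_\gamma=\sum_T\frac{n(T)}{|\Aut T|}\,q_{\gamma_1}\cdots q_{\gamma_k}.
\end{equation}
The sum runs over isomorphism classes of types with positive end $\gamma$. Here isomorphisms may permute and rotate the negative ends, but they fix the parametrized positive end. Other conventions differ from this one by rescaling the generators. Only orbits of action smaller than that of $\gamma$ occur in $\partial q_\gamma$.

The same formula defines the unital chain map $\Phi:A(Y_+)\to A(Y_-)$ of a cobordism. In the trivial cobordism, the only building from $\gamma$ to an orbit of the same action is the trivial cylinder, which is regular. So in that case
\begin{equation}\label{eq:triangular}
\Phi(q_\gamma)=q_\gamma+(\text{a polynomial in orbits of smaller action}),
\end{equation}
and $\Phi$ is an isomorphism. The map of an interpolation is a quasi-isomorphism. Indeed, if we compose it on either side with a map in the opposite direction, then one-parameter families give a chain homotopy to the map of a trivial cobordism.

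Finally, the vanishing theorem for overtwisted manifolds holds in this construction, see \cite[Section~1]{Pardon}.

\subsection{Contractible orbits}
If all negative ends of a type are contractible, then so is the positive end. Hence the ideal $I\subset A(Y)$ generated by the non-contractible orbits is preserved by $\partial$. It is also preserved by the maps and homotopies used for invariance. The quotient $A^c(Y)=A(Y)/I$ is one of the variants of contact homology listed in \cite{Pardon}. The projection is unital, so
\begin{equation}\label{eq:implies}
HC^c_*(Y,\xi)\neq0\quad\Longrightarrow\quad HC_*(Y,\xi)\neq0.
\end{equation}

\begin{lemma}\label{lem:functor}
Let $X$ be a Liouville cobordism from $Y_-$ to $Y_+$ such that $\pi_1(Y_+)\to\pi_1(X)$ is injective. Here $Y_-$ may be disconnected or empty. If $HC^c_*(Y_-)\neq0$, then $HC^c_*(Y_+)\neq0$.
\end{lemma}

\begin{proof}
Suppose that the negative ends of a type in $X$ are contractible in $Y_-$. Then the positive end is contractible in $X$, and hence in $Y_+$. So $\Phi$ induces a unital chain map $A^c(Y_+)\to A^c(Y_-)$.
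\end{proof}

\section{Chain complex of the universal cover}\label{sec:complex}

\subsection{Lifting the differential}
Let $\tY$ be the universal cover of $Y$ and $\pi$ the deck group. We use the same symbols for $\lambda$, $J$ and their lifts. The closed Reeb orbits in $\tY$ are the lifts of the contractible orbits in $Y$. Define the vector space $\widetilde V$ and the algebra $\tA(Y)$ from these orbits, as in Section~\ref{sec:counts}. Every element of $\tA(Y)$ involves only finitely many orbits.

To a type in $\tY$ we assign the count of its projection to $Y$, and we define $\partial$ on $\tA(Y)$ by \eqref{eq:diff}. In the same way an interpolation on $Y$ gives a map $\widetilde\Phi$ of lifted algebras.

\begin{proposition}\label{prop:lift}
\leavevmode
\begin{enumerate}
\item $\tA(Y)$ is a differential graded algebra on which $\pi$ acts. Its quotient by the ideal generated by all $gx-x$, with $g\in\pi$, is $A^c(Y)$.
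\item The map $\widetilde\Phi$ is a quasi-isomorphism of differential graded algebras.
\item A monomial occurs in $\partial q_\gamma$ or in $\widetilde\Phi(q_\gamma)$ only if there is a building over $\tY$ with these asymptotics.
\end{enumerate}
\end{proposition}

\begin{proof}
The fundamental group of a genus $0$ surface is normally generated by its boundary loops. So a type in $Y$ with contractible ends lifts to $\tY$, and the lift is determined by a lift of the parametrized positive end. Fix such a lift $\tilde\gamma$ of $\gamma$. Then projection identifies the types with positive end $\tilde\gamma$, together with their isomorphisms, with the types that have positive end $\gamma$ and contractible negative ends.

The same is true for trees and buildings. Indeed, an orbit along which such a type breaks is contractible, because it is the positive end of the part of the tree below it. It follows that the lifted sums are finite, and (3) follows from (V2).

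The terms of $\partial^2q_{\tilde\gamma}$ are indexed by trees with two vertices. Collect those that glue to a given type $\widetilde T$. They all carry the same monomial, namely the product of the negative ends of $\widetilde T$. Their coefficients are those of the projected trees, so they add up to zero by (V3) for the projection of $\widetilde T$. Hence $\partial^2=0$.

The chain map and chain homotopy identities are also instances of (V3), so they lift by the same argument. For a disconnected type one lifts each component according to its own positive end. The lifted map of a trivial cobordism has the form \eqref{eq:triangular}, and there are only finitely many action values below any bound. So this map is an isomorphism, and (2) follows as in Section~\ref{sec:counts}.

Deck transformations preserve the counts. The coinvariants of $\widetilde V$ are, by definition, the part of $V$ spanned by contractible orbits. The identification of types above shows that $q_{\tilde\gamma}\mapsto q_\gamma$ is a chain map to $A^c(Y)$. This proves (1).
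\end{proof}

\subsection{Finite covers}
Let $p:Y'\to Y$ be a connected finite cover, equipped with the lift of $(\lambda,J)$ and an arbitrary choice $\theta'$. The algebras $\tA(Y')$ and $\tA(Y)$ have the same generators and count the same curves, but they do so with different choices. The next lemma is the one place where we use the construction of the counts, and not only (V1)--(V3).

\begin{lemma}\label{lem:finite}
There is a $\pi_1(Y')$-equivariant isomorphism of differential graded algebras $\Psi:\tA(Y')\to\tA(Y)$. It has the form \eqref{eq:triangular}, and a monomial occurs in $\Psi(q_\gamma)$ only if there is a $J$-holomorphic building over $\tY$ with these asymptotics.
\end{lemma}

\begin{proof}
We only consider trees $T'$ in $Y'$ all of whose orbits are contractible. This class is closed under degeneration, concatenation and passing to subtrees. By unique lifting, composition with $p$ is a homeomorphism $\Mbar(T')\to\Mbar(pT')$ that respects strata and orientation lines.

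In \cite[Section~3]{Pardon} each moduli space is given an implicit atlas, indexed by the thickening data attached to the subtrees of the given tree. A thickening datum provides a divisor in the target, used to stabilize the domain, and a finite-dimensional space of inhomogeneous terms for the Cauchy--Riemann equation. Both pull back under $p$. Composition with $p$ identifies the corresponding thickened moduli spaces, again by unique lifting. So the pulled back data give a second system of atlases for $Y'$, isomorphic to the system for $Y$.

A choice $\theta$ is a diagram of chain maps attached to each tree, built on these atlases and compatible with degeneration and concatenation \cite[Section~4]{Pardon}. By evaluating it on the trees $pT'$ we obtain a choice $p^*\theta$ for the second system. Its counts are $n(T')=n(pT')$.

Now form the atlases for the trivial cobordism over $Y'$ with one change: to a subtree that lies entirely in the lower symplectization we attach only the pulled back thickening data. Apart from the requirement that the charts cover, the axioms of an atlas and the compatibilities between atlases hold for any collection of thickening data. The charts still cover. Indeed, the data attached to the other trees are unchanged, and the moduli spaces of the lower symplectization are covered because those of $Y$ are.

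The extension of choices from the two ends to the cobordism in \cite[Section~4]{Pardon} is an induction over trees that uses only these axioms and compatibilities. Hence $(\theta',p^*\theta)$ extends, and we get counts satisfying (V2) and (V3). As in Proposition~\ref{prop:lift}, they define an equivariant chain map $\Psi$. By (V2) it has the two stated properties, and so it is an isomorphism.
\end{proof}

\begin{corollary}\label{cor:virtual}
If a finite cover $Y'$ of $Y$ is algebraically overtwisted, then $HC^c_*(Y,\xi)=0$.
\end{corollary}

\begin{proof}
The composition of $\Psi$ with the projection to $A^c(Y)$ is $\pi_1(Y')$-invariant. It therefore gives unital chain maps $A(Y')\to A^c(Y')\to A^c(Y)$. Since $1$ is exact in the first algebra, it is exact in the last.
\end{proof}

\subsection{Descent}
To go in the other direction, it is not enough to know that $\tA(Y)$ has non-zero homology, because $1$ may become exact in a quotient. We use the following equivariant version of the lifting lemma of rational homotopy theory \cite{FHT}.

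\begin{lemma}\label{lem:descent}
Write $\tA=\tA(Y)$.
\begin{enumerate}
\item If $H_*(\tA)=\Q$, then $HC^c_*(Y,\xi)=\Q$, and there is a quasi-isomorphism of differential graded algebras $\epsilon:A^c(Y)\to\Q$.
\item If the Conley--Zehnder index defines a $\Z$-grading on $\tA$ for which $H_0(\tA)=\Q$ and $H_k(\tA)=0$ for $k<0$, then $HC^c_*(Y,\xi)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case put $B=\Q\subset\tA$. In the second case let $B$ be spanned by the elements of positive degree and the cycles of degree $0$. Then $B$ is a $\pi$-invariant differential subalgebra, its inclusion is a quasi-isomorphism, and there is a $\pi$-invariant map of differential graded algebras $B\to\Q$.

Let $\tA[t,dt]$ be the tensor product of $\tA$ with the polynomial differential forms on the line, and put
$$
P=\{x\in\tA[t,dt]~|~x|_{t=0}\in B\}.
$$
Evaluation at $t=1$ is an equivariant surjection $\rho:P\to\tA$. It is a quasi-isomorphism, because $P$ is the direct sum of $B$ and the acyclic complex of forms that vanish at $t=0$. We shall construct an equivariant map of differential graded algebras $H:\tA\to P$ with $\rho H=\mathrm{id}$.

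Decompose $\widetilde V=V_1\oplus V_2\oplus\cdots$ according to increasing action. A closed orbit in $\tY$ is compact, so its stabilizer in $\pi$ is finite. Hence each $V_i$ is a sum of representations induced from finite subgroups, and it is a projective $\Q[\pi]$-module.

Suppose that $H$ has been defined on the subalgebra generated by $V_1,\dots,V_{i-1}$. This subalgebra contains $\partial V_i$. Since $\rho$ is surjective with acyclic kernel, the equivariant map
$$
(\partial,\rho):P\longrightarrow\{(z,x)\in P\times\tA~|~\partial z=0,\ \rho z=\partial x\}
$$
is surjective. By projectivity the map $v\mapsto(H\partial v,v)$ on $V_i$ has an equivariant lift to $P$ that preserves degrees. This lift defines $H$ on $V_i$ and completes the induction.

The composition of $H|_{t=0}$ with $B\to\Q$ is $\pi$-invariant. By Proposition~\ref{prop:lift} it descends to a unital chain map $\epsilon:A^c(Y)\to\Q$. So $1$ is not exact in $A^c(Y)$, which proves (2). In the first case $H$ descends to a map $A^c(Y)\to A^c(Y)[t,dt]$ that equals $\epsilon$ at $t=0$ and the identity at $t=1$. The two evaluations agree on homology, so every class is a multiple of $1$.
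\end{proof}

\section{Holomorphic curves}\label{sec:curves}
We shall change the contact form on $\tY$ far away from a given orbit, and we need to know that the curves starting at this orbit do not reach the change. The required distance must be independent of how the form is changed.

In this section $Z$ is a regular cover of a closed contact manifold, and $(\lambda_0,J_0)$ is the lift of a contact form and a cylindrical almost complex structure. We assume that the closed Reeb orbits of $\lambda_0$ in $Z$, if there are any, are non-degenerate. We measure distances and areas with the metric $da^2+\lambda_0^2+d\lambda_0(\cdot,J_0\cdot)$ on $\R\times Z$.

\begin{proposition}\label{prop:confine}
For every non-empty compact set $K\subset Z$ and every $L>0$ there is a compact neighborhood $K'$ of $K$ with the following property. Consider any interpolation on $SZ$ that equals $(\lambda_0,J_0)$ over $K'\setminus K$. Then every curve whose positive end lies in $K$ and has action at most $L$ is contained in $\R\times K'$.
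\end{proposition}

Nothing is assumed over $K$ or outside $K'$. The ingredients of the proof are familiar from \cite{Hofer,BEHWZ}: a curve needs area in order to move, and where it has little $d\lambda_0$-energy it stays close to a closed orbit.

We take $K'=\{y~|~\dist(y,K)\leq R\}$, where $R$ will be chosen at the end, and we put $W=K'\setminus K$. Let $u=(a,v):\Sigma\to\R\times Z$ be a curve as in the statement, and let
$$
r=\dist(v,K):\Sigma\longrightarrow\R.
$$
All constants below depend only on $L$ and $(Z,\lambda_0,J_0)$.

\subsection{Energy estimates}
Write $\lambda^\pm=e^{f^\pm}\lambda_0$. Let $\beta$ be the $1$-form that equals $e\lambda^+$ for $a\geq f^++1$, equals $e^{-1}\lambda^-$ for $a\leq f^--1$, and equals $e^a\lambda_0$ in between. It is locally Lipschitz, and $u^*d\beta\geq0$. Stokes' theorem gives
$$
\int_\Sigma u^*d\beta\leq eL.
$$
It also bounds by $eL$ the integral of $\beta$ along the preimage of a regular level $\{a=f^++s\}$ with $s>1$, or $\{a=f^-+s\}$ with $s<-1$. Along these level curves $\beta$ is positive, because the almost complex structure is cylindrical there. So the bound also holds for their parts over $W$, and we may integrate it with respect to $s$.

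Over $W$ we have $f^\pm=0$, and the area form of $u$ is $u^*(da\wedge\lambda_0+d\lambda_0)$. This is at most $e\,u^*(da\wedge\beta+d\beta)$ for $|a|>1$ and at most $e\,u^*d\beta$ for $|a|<1$. With $E=2e^2L$ we obtain, for all $s\in\R$,
\begin{equation}\label{eq:energy}
\operatorname{area}\big(u^{-1}([s,s+1]\times W)\big)\leq E,
\qquad
\int_{v^{-1}(W)}v^*d\lambda_0\leq E.
\end{equation}

The geometry of $\R\times Z$ is bounded and $u$ is proper. By the monotonicity lemma there is therefore a constant $c>0$ such that
\begin{equation}\label{eq:mono}
u\text{ has area at least }c\text{ in the unit ball around }u(z)\text{ if }1\leq r(z)\leq R-1.
\end{equation}

\begin{lemma}\label{lem:diam}
There is a constant $D$ with the following property. Let $\sigma$ be a path in $\Sigma$ along which $1\leq r\leq R-1$ and $a$ varies by at most $4$. Then the image of $v\circ\sigma$ has diameter less than $D$.
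\end{lemma}

\begin{proof}
If the diameter is at least $2m$, then $u\circ\sigma$ passes through the centers of $m+1$ disjoint open unit balls. They lie over $W$, in a slab of height $6$. By \eqref{eq:energy} and \eqref{eq:mono} we have $(m+1)c\leq6E$.
\end{proof}

\subsection{Regions of small energy}
Let $N\subset Z$ be the union of the closed orbits of $\lambda_0$ with action at most $E$. By non-degeneracy there are finitely many of these up to deck transformations. So we can fix $\eta>0$ and $D'>0$ such that every component of the $\eta$-neighborhood of $N$ has diameter less than $D'$.

\begin{lemma}\label{lem:small}
There is a constant $\delta>0$ with the following property. Suppose that $D+1\leq r(z)\leq R-D-1$, and that the integral of $v^*d\lambda_0$ over
$$
u^{-1}\big([a(z)-2,a(z)+2]\times W\big)
$$
is less than $\delta$. Then $v(z)$ lies in the $\eta$-neighborhood of $N$.
\end{lemma}

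If $N$ is empty, this means that there is no such point $z$.

\begin{proof}
Suppose not. Then there are curves $u_k=(a_k,v_k)$ and points $z_k$ for which these integrals tend to $0$, while $v_k(z_k)$ is not in the $\eta$-neighborhood of $N$. The set $K$, the radius $R$ and the interpolation may depend on $k$.

Choose $b_k\in(1,2)$ such that $a_k(z_k)\pm b_k$ are regular values of $a_k$. Let $C_k$ be the component of $z_k$ in $\{|a_k-a_k(z_k)|\leq b_k\}$. By Lemma~\ref{lem:diam}, $v_k(C_k)$ stays within distance $D$ of $v_k(z_k)$, and hence in $W$. So $u_k|_{C_k}$ is a compact $J_0$-holomorphic curve of genus $0$ and area at most $4E$. Its boundary lies in the two levels $a_k(z_k)\pm b_k$.

After translations and deck transformations we may assume that $a_k(z_k)=0$ and that $v_k(z_k)$ converges to a point $y\notin N$. We now apply Fish's compactness theorem \cite{Fish}. It states that compact holomorphic curves of bounded area and genus in a compact almost Hermitian manifold, with boundary in the boundary of the manifold, have a Gromov convergent subsequence after the part in an arbitrarily thin collar is removed. We obtain a compact nodal limit with boundary in $\{|a|=b\}$ for some $b>1/2$. By monotonicity, a non-constant component of the limit passes through $(0,y)$.

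This component has no $d\lambda_0$-energy. So it is a holomorphic map to the Riemann surface $\R\times\ell$, where $\ell$ is the Reeb trajectory through $y$. Its image is compact, and it is open in $(-b,b)\times\ell$. Hence it contains all of $(-b,b)\times\ell$, and $\ell$ is a closed orbit. By \eqref{eq:energy} the action of $\ell$ is at most $E$. Thus $y\in N$, which is a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:confine}}
Call an integer $j$ \emph{heavy} if the integral of $v^*d\lambda_0$ over $u^{-1}([j-3,j+3]\times W)$ is at least $\delta$. By \eqref{eq:energy} there are at most $7E/\delta$ heavy integers. Call a point $z\in\Sigma$ heavy if $1\leq r(z)\leq R-1$ and $|a(z)-j|\leq1$ for some heavy $j$.

The unit balls around the images of heavy points lie in the sets $[j-2,j+2]\times W$ with $j$ heavy. The total area of $u$ in these sets is at most $28E^2/\delta$. By \eqref{eq:mono}, a collection of heavy points whose $r$-values are at least $2$ apart has at most $M=\lceil28E^2/(c\delta)\rceil$ members. So the $r$-values of all heavy points lie in $M$ intervals of length $4$.

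Now choose $R$ so large that the complement of any $M$ intervals of length $4$ in $[D+1,R-D-1]$ contains a closed interval of length $D'$. For our curve we obtain such an interval $F$ that contains no $r$-value of a heavy point.

The function $r$ tends to $0$ at the positive puncture. If $v$ left $K'$, there would be a path in $r^{-1}(F)$ along which $r$ runs from one end of $F$ to the other. At each point $z$ of this path, the integer nearest to $a(z)$ is not heavy, so Lemma~\ref{lem:small} applies. Hence $v$ maps the path into a single component of the $\eta$-neighborhood of $N$. But such a component has diameter less than $D'$. This contradiction proves the proposition. \qed

\section{Contact homology of the universal cover}\label{sec:computation}
We now prove Theorem~\ref{thm:cover}. Fix a non-degenerate form $\lambda$ on $Y$, a cylindrical $J$ and a choice $\theta$, and write $\tA=\tA(Y)$. By Lemma~\ref{lem:descent} it is enough to show that $H_*(\tA)=\Q$.

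By assumption, the contact structure on $\tY$ has a second positive contact form $\mu_0$ which has no closed Reeb orbits and which is lifted from some closed manifold. For the standard $\R^{2n-1}$ we can take $\mu_0=\pm(dz-\sum y_i\,dx_i)$, which is lifted from a compact quotient of the Heisenberg group. The form $\mu_0$ is not assumed to be $\pi$-invariant, and the ratio of $\lambda$ and $\mu_0$ need not be bounded. For this reason we compare them only on compact sets.

\subsection{Choice of contact forms}
Fix an element $x\in\tA$. There is a finite non-empty set $\cO$ of closed orbits in $\tY$, good or bad, with two properties:
\begin{itemize}
\item it contains the orbits that occur in $x$;
\item if the positive end of a $J$-holomorphic curve is in $\cO$, then so are its negative ends.
\end{itemize}
Indeed, by Proposition~\ref{prop:confine} a given positive end allows only finitely many negative ends. Those different from the positive end have smaller action, so the process of adding them stops. (If $\lambda$ has no closed orbits in $\tY$, then $\tA=\Q$ and there is nothing to prove.) Let $K$ be the union of the orbits in $\cO$ and let $L$ be their largest action. We make the following choices, in this order.

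\begin{enumerate}
\item Apply Proposition~\ref{prop:confine} to $(\lambda,J)$, $K$ and $L$. Let $K_0$ be a smooth compact domain that contains the resulting set. Let $K_1$ be a smooth compact domain that contains $K_0$ in its interior.
\item Let $\mu$ be a positive constant multiple of $\mu_0$ with $\mu\leq\lambda$ on $K_1$. Let $J_\mu$ be cylindrical for $\mu$ and lifted from the same closed manifold as $\mu$.
\item Apply Proposition~\ref{prop:confine} to $(\mu,J_\mu)$, $K_1$ and $L$. Let $K_2$ be a smooth compact domain that contains the resulting set.
\item Only finitely many $g\in\pi$ satisfy $gK_2\cap K_2\neq\emptyset$. By residual finiteness there is a subgroup of finite index that contains none of them except $1$. Let $Y'$ be the corresponding cover of $Y$. Then $K_2$ embeds in $Y'$.
\end{enumerate}

Next we choose non-degenerate contact forms $\lambda_3$, $\lambda_2$ and $\lambda_1$ on the closed manifold $Y'$ such that
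\begin{align*}
\lambda_3&=\mu\text{ on }K_2;\\
\lambda_2&=\lambda\text{ on }K_0,\qquad\lambda_2=\mu\text{ on }K_2\setminus K_1,\qquad2\lambda_2>\lambda_3;\\
\lambda_1&=\lambda\text{ on }K_0,\qquad2\lambda_1>\lambda,\qquad2\lambda_1>\lambda_2.
\end{align*}
If we ignore non-degeneracy, such forms exist because $\mu\leq\lambda$ on $K_1$. A closed orbit contained in the closed set on which a form is prescribed is an orbit of $\lambda$, so it is already non-degenerate. The other orbits become non-degenerate after a generic small perturbation away from that set, which does not affect the strict inequalities.

Choose cylindrical structures for these forms that agree with $J$ or $J_\mu$ over the sets where the forms are prescribed. Choose interpolations from $\lambda_1$ to $\lambda$ and from $\lambda_1$ to $\lambda_2$ that equal $(\lambda,J)$ over $K_0$. Choose an interpolation from $\lambda_2$ to $\lambda_3$ that equals $(\mu,J_\mu)$ over $K_2\setminus K_1$. The auxiliary choices in (V1) are arbitrary.

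Let $\tA_0,\tA_1,\tA_2,\tA_3$ be the lifted algebras of $Y'$ for the forms $\lambda,\lambda_1,\lambda_2,\lambda_3$. Proposition~\ref{prop:lift} and Lemma~\ref{lem:finite} give unital quasi-isomorphisms
\begin{equation}\label{eq:zigzag}
\tA\xleftarrow{\ \Psi\ }\tA_0\xleftarrow{\ \Phi_{10}\ }\tA_1
\xrightarrow{\ \Phi_{12}\ }\tA_2\xrightarrow{\ \Phi_{23}\ }\tA_3.
\end{equation}

\subsection{Following a cycle}
The orbits in $\cO$ are closed orbits of $\lambda$, $\lambda_1$ and $\lambda_2$. Let $S\subset\tA$ and $S_i\subset\tA_i$, for $i=0,1,2$, be the subalgebras that they generate.

\begin{lemma}\label{lem:local}
These subalgebras are preserved by the differentials. The maps $\Psi$, $\Phi_{10}$ and $\Phi_{12}$ restrict to isomorphisms between them, and $\Phi_{23}(S_2)\subset\Q$.
\end{lemma}

\begin{proof}
Consider a curve over $\tY$ with positive end in $\cO$. Suppose that it lies in the symplectization of $\lambda$, $\lambda_1$ or $\lambda_2$, or in one of the first two interpolations. By the choice of $K_0$ it is contained in $\R\times K_0$. So it is $J$-holomorphic, and its negative ends are in $\cO$. By induction on the level, the same holds for all curves in a building with positive end in $\cO$.

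Proposition~\ref{prop:lift}(3) and Lemma~\ref{lem:finite} now show that the differentials and the three maps respect the subalgebras. All buildings involved are $J$-holomorphic. Hence the only one from $\gamma\in\cO$ to an orbit of at least the same action is the trivial cylinder, and it is regular. By (V2) the restricted maps have the form \eqref{eq:triangular}, so they are isomorphisms.

Finally consider a building that contributes to $\Phi_{23}(q_\gamma)$ with $\gamma\in\cO$. By what we have just shown, its curves in the interpolation level have positive ends in $\cO$. These ends lie in $K_1$ and have action at most $L$. By the choice of $K_2$, the curves are contained in $\R\times K_2$. A negative end would be a closed orbit of $\mu$ in $\tY$, and there are none. So the building has no negative ends, and $\Phi_{23}(q_\gamma)$ is a constant.
\end{proof}

By the lemma there is an element $x_1\in S_1$ with $\Psi\Phi_{10}(x_1)=x$, and
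$$
\kappa=\Phi_{23}\Phi_{12}(x_1)
$$
is a rational number.

Suppose first that $\partial x=1$. Since $\Psi\Phi_{10}$ is injective on $S_1$, we get $\partial x_1=1$. Then $1=\partial\kappa=0$ in $\tA_3$, which is absurd. So $1$ is not exact in $\tA$.

Suppose next that $\partial x=0$. Then $x_1-\kappa$ is a cycle, and the quasi-isomorphism $\Phi_{23}\Phi_{12}$ sends it to $0$. So $x_1-\kappa$ is exact, and hence so is its image $x-\kappa$.

As $x$ was arbitrary, $H_*(\tA)=\Q$. Together with Lemma~\ref{lem:descent}(1) this proves Theorem~\ref{thm:cover}. \qed

\begin{remark}
It would not be enough to place the orbits of $x$ in a Darboux ball. The orbits of an irrational ellipsoid lie in such a ball, yet they represent non-zero classes. The ball has to contain the much larger set $K_0$, and this is the reason for passing to the universal cover.
\end{remark}

\subsection{Cylindrical contact homology}
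Recall that $I\subset A(Y)$ is generated by the non-contractible orbits. The complex $I/I^2$ is the free $A^c(Y)$-module on the good non-contractible orbits. It splits as a sum of complexes $C^{\mathfrak a}$, one for each non-trivial free homotopy class $\mathfrak a$. The maps and homotopies of Section~\ref{sec:counts} preserve $I$, $I^2$ and this splitting. So $H_*(C^{\mathfrak a})$ depends only on $(Y,\xi)$ and $\mathfrak a$.

Under the assumptions of Theorem~\ref{thm:cover} we have the quasi-isomorphism $\epsilon:A^c(Y)\to\Q$ of Lemma~\ref{lem:descent}. Filter $C^{\mathfrak a}$ by the action of its module generators. The map
$$
C^{\mathfrak a}\longrightarrow C^{\mathfrak a}\otimes_{A^c(Y)}\Q
$$
is a sum of copies of $\epsilon$ on each successive quotient, so it is a quasi-isomorphism. Its target has one generator for each good orbit in the class $\mathfrak a$. This proves the following.

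\begin{corollary}\label{cor:cyl}
Let $(Y,\xi)$ be as in Theorem~\ref{thm:cover}, and let $\mathfrak a$ be a non-trivial free homotopy class. For every non-degenerate contact form, the vector space spanned by the good orbits in the class $\mathfrak a$ has a differential whose homology depends only on $(Y,\xi)$ and $\mathfrak a$. For a form without contractible orbits, this is the usual cylindrical contact homology.
\end{corollary}

\section{Connected sums and cobordisms}\label{sec:sums}
From now on all contact manifolds have dimension $3$. We shall use the following known results.
\begin{itemize}
\item The fundamental group of a closed $3$-manifold is residually finite. A closed orientable prime $3$-manifold is $S^1\times S^2$, or its universal cover is $S^3$ or $\R^3$. Both facts follow from geometrization, see \cite{AFW}.
\item Each of $S^3$, $\R^3$ and $S^1\times S^2$ has a unique tight contact structure up to contactomorphism \cite{El92,El93}.
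\item A closed tight contact $3$-manifold is a contact connected sum of prime ones \cite{Colin,DG}.
\end{itemize}

\subsection{Proof of Theorem~\ref{thm:main}}
Corollary~\ref{cor:virtual} shows that (2) implies (3). If $\tY$ contains an overtwisted disk, then by residual finiteness the disk embeds in a finite cover. That cover has vanishing contact homology \cite{Yau}. So (3) implies (1).

It remains to show that (1) implies (2). Suppose first that $Y$ is prime and universally tight. There are three cases.

If $\tY\cong\R^3$, then $\tY$ is standard, and $HC^c_*(Y,\xi)=\Q$ by Theorem~\ref{thm:cover}.

If $\tY\cong S^3$, then $\tY$ is the standard sphere and $\tA(Y)$ is $\Z$-graded. By Lemma~\ref{lem:finite} with $Y'=\tY$, its homology is the contact homology of the standard sphere. On an irrational ellipsoid all generators have positive even degree. So this homology is $\Q$ in degree $0$ and vanishes in negative degrees, and Lemma~\ref{lem:descent}(2) applies.

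If $Y\cong S^1\times S^2$, then $Y$ bounds the Liouville domain $S^1\times B^3$, and the inclusion is injective on $\pi_1$. We apply Lemma~\ref{lem:functor} with $Y_-=\emptyset$.

In general write $Y=Y_1\#\cdots\#Y_m$ with each $Y_i$ prime. Every summand is universally tight. Indeed, suppose that $Y_i$ had an overtwisted cover of finite degree $d$. Its connected sum with $d$ copies of each of the other summands would be an overtwisted cover of $Y$. Hence $HC^c_*(Y_i)\neq0$ for all $i$, and
$$
HC^c_*(Y_1\sqcup\dots\sqcup Y_m)=HC^c_*(Y_1)\otimes\dots\otimes HC^c_*(Y_m)\neq0.
$$
Weinstein $1$-handles give a Liouville cobordism $X$ from this disjoint union to $Y$. Seen from $Y$, it consists of $3$-handles, so $\pi_1(Y)\to\pi_1(X)$ is an isomorphism. Lemma~\ref{lem:functor} gives $HC^c_*(Y,\xi)\neq0$. \qed

\subsection{Proof of Corollary~\ref{cor:cob}}
By Theorem~\ref{thm:main} and \eqref{eq:implies} we have $HC_*(Y_-)\neq0$. The cobordism map is unital, so $HC_*(Y_+)\neq0$ and $Y_+$ is tight. Statement (2) follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:functor}.

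For (3) we use point constraints, which Moreno and Zhou \cite{MZ} constructed with Pardon's methods. Counting the curves that pass through a given point of the symplectization defines a derivation $U$ of $A(Y)$ that commutes with $\partial$. On homology, $U$ commutes with the map of a connected Liouville cobordism. For the standard sphere there is a class $q$ with $U(q)=1$. It is given by the shortest orbit of an ellipsoid, which bounds one plane through a generic point.

If $Y_+$ were the standard sphere, then we would have $U(\Phi q)=1$ in $HC_*(Y_-)$. The derivation $U$ preserves the ideal $I$, for the same reason as $\partial$ does. So the same equation would hold in $HC^c_*(Y_-)$. But $Y_-$ is aspherical and universally tight, so $HC^c_*(Y_-)=\Q$, and a derivation vanishes on constants. \qed

\subsection{Further remarks}
Theorem~\ref{thm:cover} says that the contractible orbits of a universally tight aspherical $3$-manifold cancel in contact homology. It does not say that they can be removed by changing the contact form, and we do not know whether these manifolds are hypertight.

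We also do not know how large the invariant of Corollary~\ref{cor:cyl} is. Colin and Honda \cite{CH13} expect exponential growth of the number of Reeb orbits for universally tight contact structures on hyperbolic manifolds. A first step towards a homological version of this would be the following.

\begin{conjecture}
A closed aspherical universally tight contact $3$-manifold has non-zero cylindrical contact homology in some non-trivial free homotopy class.
\end{conjecture}

\end{document}
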